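# Rough acoustic media that no wave can tell apart

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that uniqueness fails in the inverse problem for the acoustic wave equation with bounded, measurable, uniformly positive scalar coefficients. In every dimension $n\ge3$ we construct two different media that agree outside a cube and produce identical waves there, for every exterior source and for all time. They have the same boundary data at every frequency and the same boundary spectral data. In the positive direction, we show that in any known rough background a single echo determines the exact travel time to a penetrable obstacle.

## 1. Introduction

A *medium* is a pair $(\gamma,\kappa)$ of scalar measurable functions on $\mathbb R^n$, bounded above and below by positive constants. Waves in it solve
$$\kappa\,\partial_t^2u=\operatorname{div}(\gamma\nabla u).\tag{1}$$
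In acoustics, $1/\gamma$ is the density and $\kappa$ is the compressibility.

For $\gamma=1$, Ikehata [1] showed that a single wave detects a penetrable obstacle in any known background, and he bounded the distance to it from above and below. Two questions remain. What exactly does the echo measure? Would more measurements determine the obstacle, or the whole medium? The second question is Gel'fand's inverse problem for bounded measurable coefficients.

### Previous results

Smooth media are determined by dynamical or spectral boundary data, by the work of Belishev, Kurylev and Tataru [2–4]. For $n\ge3$ and $\gamma\in C^{1,1}$, two frequencies suffice (Nachman [5]). Honda and Lu [6] recently proved uniqueness for a class of nonsmooth spaces with Ricci curvature bounded below.

At zero frequency, every $\gamma$ is determined when $n=2$ (Astala–Päivärinta [7]). OpenAI [8] recently constructed two bounded measurable scalar conductivities in $\mathbb R^3$ with the same zero-frequency data. Chen, Jiang, Liu and Tao [9] extended this to $n\geq 3$ and to $W^{s,p}$ with $sp<1/2$, and proved uniqueness in $W^{1,2}$. Smooth anisotropic counterexamples exist at one fixed nonzero frequency [10].

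Each of these counterexamples concerns a single frequency, whereas time-domain data contain all frequencies. Transformation cloaks work at all frequencies, but they use degenerate anisotropic coefficients [11].

For the first question, exact formulas were known for special backgrounds, such as a one-dimensional wall [1] and two homogeneous half-spaces [12, 13].

### New results

**Theorem A.** *Let $n\ge3$. Take any medium, for example $\gamma=\kappa=1$, and any closed cube $C$. By changing the medium inside $C$ one can obtain two media $(\gamma_1,\kappa_1)$ and $(\gamma_2,\kappa_2)$ with the following properties.*

*There is a nonempty open set on which $\gamma_1\ne\gamma_2$ and $\kappa_1\ne\kappa_2$ everywhere. There is a unitary operator $S:L^2(\kappa_1dx)\to L^2(\kappa_2dx)$, mapping $H^1(\mathbb R^n)$ onto itself, such that*
$$S\varphi=\varphi\ \text{ outside }C\quad(\varphi\in L^2),\qquad \int\gamma_2|\nabla S\varphi|^2=\int\gamma_1|\nabla\varphi|^2\quad(\varphi\in H^1).\tag{2}$$

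*Consequently, for every bounded Lipschitz domain $\Omega\supset C$:*

1. *Sources and initial data supported outside $C$ generate waves in the two media that coincide outside $C$ for all time.*
2. *The two media have the same Dirichlet-to-Neumann map for (1) on $\partial\Omega\times(0,\infty)$. They have the same Cauchy data on $\partial\Omega$ for $\operatorname{div}(\gamma\nabla u)+\lambda\kappa u=0$, for every $\lambda\in\mathbb C$.*
3. *They have the same Dirichlet eigenvalues in $\Omega$, with orthonormal eigenbases that coincide outside $C$. The same holds for Neumann eigenvalues.*

Taking $\lambda=0$ recovers the nonuniqueness theorem of [8]. By [7], the restriction $n\ge3$ is necessary.

For the positive result, let $n\geq1$ and fix a background $(\gamma_0,\kappa_0)$. An *obstacle* is a nonempty bounded open set $\mathcal O$ with a medium $(\gamma,\kappa)$ equal to the background outside $\mathcal O$. We require:

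- either $\gamma\ge\gamma_0$ and $\kappa\ge\kappa_0$ (a *positive* obstacle), or both reverse inequalities (a *negative* obstacle);
- one of $|\gamma-\gamma_0|$, $|\kappa-\kappa_0|$ is bounded away from zero on compact subsets of $\mathcal O$.

Let $B$ be a ball with $\overline B\cap\overline{\mathcal O}=\emptyset$. Call a Lipschitz function $\psi$ *admissible* if $\psi=0$ on $B$ and $\gamma_0|\nabla\psi|^2\le\kappa_0$ a.e. Put
$$d(x)=\sup\{\psi(x):\psi\text{ admissible}\},\qquad \delta=\inf_{\mathcal O}d.$$
For continuous coefficients, $\delta$ is the usual travel time from $B$ to $\mathcal O$.

Let $f\in L^2$ be positive a.e. on $B$ and zero elsewhere. Let $u$ solve (1) with $u(0)=0$ and $\partial_tu(0)=f$. For $\tau>0$, let $v\in H^1(\mathbb R^n)$ solve $\operatorname{div}(\gamma_0\nabla v)-\tau^2\kappa_0v+\kappa_0f=0$. Ikehata's indicator is
$$I(\tau)=\int_B\kappa_0f\Big(\int_0^Te^{-\tau t}u\,dt-v\Big)dx.$$

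**Theorem B.** *If $T>2\delta$, then*
$$\lim_{\tau\to\infty}\frac1{2\tau}\log|I(\tau)|=-\delta,$$
*and $e^{\tau T}I(\tau)$ tends to $-\infty$ for a positive obstacle and to $+\infty$ for a negative one. If $T<2\delta$, or if there is no obstacle, then $e^{\tau T}I(\tau)\to0$.*

This replaces the estimates (1.5) and (1.6) of [1] by an equality. Although the travel time is always determined, the obstacle need not be.

**Corollary C.** *For $n\ge3$ there are a background and two disjoint connected positive obstacles whose media satisfy conclusions 1–3 of Theorem A. For another background, the same holds for two different positive obstacles with Lipschitz boundaries and both contrasts uniformly bounded below.*

**Scope.** The media in Theorem A have large contrast and the same sound speed $\sqrt{\gamma/\kappa}$. We do not decide whether a rough sound speed is itself always determined, and we do not treat Maxwell's equations.

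### Method and credit

We embed in $\mathbb R^n$ an infinite tree along which waves propagate exactly as in one dimension, at every frequency. Each branch point is a "lakes of Wada" set, the common boundary of several disjoint domains that deliver the same flux measure to it. The operator $S$ acts on tree waves by exchanging two branches. It acts on their orthogonal complement by a change of gauge.

The use of a gauge factor that is harmonic off a self-similar Cantor set comes from [8], with a precursor in [14]. The new ingredients are the junction of Proposition 2 and the splitting in Section 4, which together handle all frequencies at once. For the Laplacian, such a junction is excluded by Tsirelson's theorem [15]. Cubical constructions of Wada type appear in [16], and coefficients are fitted to a prescribed Green function in [17]. Section 2 uses the Baire category form of convex integration [18, 19]. Theorem B combines the inequalities of [1] with the logarithmic method for heat kernel asymptotics [20, 21].

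## 2. Making one field isotropic

**Lemma 1.** *For each $\Lambda>1$ there are $0<a<b$ and $\Lambda'$ with the following property. Let $O\subset\mathbb R^n$ be bounded and open. Let $E,J:O\to\mathbb R^n$ and $\eta:O\to(0,\infty)$ be continuous, with $|E|,|J|\le\Lambda$ and $E\cdot J\ge1/\Lambda$.*

*Then there are a Lipschitz function $\varphi$ and a bounded divergence-free field $Y$ on $\mathbb R^n$, both zero outside $O$, and a measurable $\gamma:O\to\{a,b\}$, such that $|\varphi|\le\eta$ and*
$$J+Y=\gamma\,(E+\nabla\varphi),\qquad 1/\Lambda'\le|E+\nabla\varphi|\le\Lambda'\quad\text{a.e. in }O.$$

*Proof.* **An open set of states.** Put $a=1/b$. Write a state $z=(E,J)\in\mathbb R^{2n}$ as $E=p+q$, $J=ap+bq$. As $b\to\infty$, the directions of $p,q$ tend to those of $E,J$, uniformly on the compact set of states allowed by the hypothesis. For large $b$, that set therefore lies in the open cone
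$$\mathcal V=\{(a+b)\,p\cdot q>2|p||q|\}.$$
On $\mathcal V$, the quadratic $(p-\lambda q)\cdot(ap-\lambda bq)$ has two distinct positive roots. Let $\lambda$ be the smaller one. It is continuous in $z$, and $\lambda^2|q|^2<(a/b)|p|^2$. Set
$$\alpha=\frac\lambda{1+\lambda},\quad E'=\frac p\alpha,\quad E''=\frac q{1-\alpha},\quad z'=(E',aE'),\quad z''=(E'',bE'').$$
Then $z=\alpha z'+(1-\alpha)z''$, and $z'-z''=(\xi,\xi')$ satisfies $\xi\ne0$ and $\xi\cdot\xi'=0$.

Along the open segment $(z',z'')$, the vectors $p,q$ are only multiplied by positive numbers. Hence this segment lies in $\mathcal V$, and all its points have the same $E',E''$. For large $R$, the bounded open set
$$\mathcal U=\{z\in\mathcal V:\ 1/R<|E'|,|E''|<R\}$$
contains the allowed states and is a union of such segments. On $\mathcal U$,
$$E\cdot J=\alpha a|E'|^2+(1-\alpha)b|E''|^2\ge a/R^2.\tag{3}$$

**Oscillations.** Let $\mathcal X_0$ consist of the maps $z=(E+\nabla\varphi,J+Y):O\to\mathcal U$ with $\varphi,Y\in C_c^\infty(O)$, $\operatorname{div}Y=0$ and $|\varphi|<\eta$. Put $\Phi(z)=\int_O\min(|p|,|q|)$. We claim that every weak $L^2$ neighbourhood of $z\in\mathcal X_0$ contains elements of $\mathcal X_0$ with arbitrarily small $\Phi$.

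Fix $\varepsilon>0$ and $x_0\in O$, and take the segment through $z(x_0)$. Choose a smooth periodic $H$ such that $z(x_0)+H'(t)(\xi,\xi')$ stays in a compact part of the open segment, and is within $\varepsilon$ of an endpoint for a fraction at least $1-\varepsilon$ of the period. For a cutoff $0\le\chi\le1$ in a small ball about $x_0$, put
$$\varphi_\omega=\omega^{-1}\chi H(\omega\xi\cdot x),\qquad Y_\omega=|\xi|^{-2}\big[(\xi\cdot\nabla\varphi_\omega)\xi'-(\xi'\cdot\nabla\varphi_\omega)\xi\big].$$
Then $\operatorname{div}Y_\omega=0$, and
$$(\nabla\varphi_\omega,Y_\omega)=\chi H'(\omega\xi\cdot x)(\xi,\xi')+O(1/\omega).$$
This tends weakly to zero. On every sufficiently small ball, adding it keeps $z$ in $\mathcal X_0$ for large $\omega$. By Vitali's theorem, finitely many disjoint such balls cover $O$ up to measure $\varepsilon$. Taking $\chi=1$ on most of each ball gives $\Phi=O(\varepsilon)$, which proves the claim.

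**The limit.** The weak closure $\mathcal X$ of $\mathcal X_0$ is compact and metrizable. The identity from $\mathcal X$ to strong $L^2$ is a pointwise limit of continuous maps, namely finite-rank projections. By Baire's theorem it has a point of continuity $z$. By the claim, $\Phi(z)=0$. Thus, almost everywhere, $z\in\overline{\mathcal U}$ and either $p=0$ or $q=0$. This gives $\gamma$, and (3) gives the lower bound. The properties of $\varphi$ and $Y$ pass to the limit. ∎

## 3. Lakes of Wada with a common flux

Let $n\ge3$. Fix an integer $s$ with
$$m:=s^n>(2s+1)^{n-2}.$$
For $n=3$ one may take $s=2$. Let $C=[\frac12,2s+\frac32]^n$. Let $C_1,\dots,C_m$ be the closed unit cubes centred at the points of $\{2,4,\dots,2s\}^n$, and let $C_0=\mathbb R^n\setminus\operatorname{int}C$.

Let $\sigma_i$ be normalized surface measure on $\partial C_i$. We write $\sigma(\zeta)=\int\zeta\,d\sigma$, and $\mathcal H$ for the space of continuous functions in $H^1_{\rm loc}(\mathbb R^n)$.

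**Proposition 2.** *There are disjoint connected open sets $D_i\supset C_i$ $(0\le i\le m)$ such that $W=\mathbb R^n\setminus\bigcup_iD_i$ is null. There are also a probability measure $\mu$ on $W$, a measurable $\gamma$ taking two positive values, an exponent $\theta\in(0,\frac12)$ and Lipschitz functions $u_i$, such that with $L_i=D_i\setminus C_i$,*
$$u_i=1\text{ on }C_i,\qquad0<u_i<1\text{ in }L_i,\qquad u_i=0\text{ outside }D_i,$$
$$|\nabla u_i|\asymp u_i^\theta\quad\text{a.e. in }L_i,\tag{4}$$
$$\int\gamma\nabla u_i\cdot\nabla\zeta=\sigma_i(\zeta)-\mu(\zeta)\quad(\zeta\in\mathcal H).\tag{5}$$

The essential points are that $\mu$ does not depend on $i$ and that (4) is two-sided. The proof occupies the rest of this section. Constants never depend on the generation $k$.

### 3.1. The lakes

Let $N=2M+1$, where $M$ is odd and large in terms of $n$ and $m$. Put $\ell_k=N^{-k}$. The *$k$-cube* with index $p\in\mathbb Z^n$ is $\ell_k(p+[-\frac12,\frac12]^n)$. Its $N^n$ *subcubes* are the $(k+1)$-cubes with indices $Np+y$, where $y\in\{-M,\dots,M\}^n$. We call $y$ the *local coordinates*.

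A *$k$-complex* is a union of closed cells, of any dimensions, of the cubical grid with vertex set $2\ell_k\mathbb Z^n$. The centres of these cells are exactly the centres of the $k$-cubes. The dimension of a cell is the number of odd entries in the corresponding index.

Write $X^{+t}$ for the closed $t$-neighbourhood of $X$ in the maximum norm. For a $k$-complex $X$, the set $X^{+\ell_k/2}$ is the union of the $k$-cubes centred in $X$. Disjoint complexes give disjoint such sets.

We construct disjoint $k$-complexes $X_i^k$ and *lakes* $A_i^k=(X_i^k)^{+\ell_k/2}$, starting with $A_i^0=C_i$. We use three terms.

- A $k$-cube contained in no $A_i^k$ is *dry*.
- An *$i$-shore $k$-facet* is a common facet of a dry $k$-cube and a $k$-cube in $A_i^k$. These facets tile $\partial A_i^k$.
- A *district* of generation $k\geq1$ is the set of dry subcubes of one dry $(k-1)$-cube. The dry $0$-cubes form a single district.

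We maintain the following property, which holds for $k=0$.

> $(*)$ Each district is connected through common facets and, for every $i$, contains a cube with an $i$-shore facet.

We also assign masses $\omega(Q)$ to dry cubes. The dry $0$-cubes have equal masses $\omega_0$ with sum one, and we maintain
$$\tfrac12\le Z^k\omega(Q)/\omega_0\le2\qquad\text{for dry $k$-cubes }Q,\tag{6}$$
with an integer $Z$ fixed in Step 3. To pass from $k$ to $k+1$, use units in which $\ell_{k+1}=1$.

**Step 1: flooding.** Put $Y_i=(X_i^k)^{+(M+1)}$. Since $M+1$ is even and less than $N$, these are disjoint $(k+1)$-complexes. Moreover $Y_i^{+1/2}=(A_i^k)^{+1}$. Thus a subcube of a dry cube is flooded exactly when it touches a lake.

**Step 2: canals.** Fix $i$, and choose an *exit facet* of each dry $k$-cube $Q$. If $Q$ has an $i$-shore facet, take one. Otherwise take the first facet crossed by a shortest chain, within the district of $Q$, leading to a cube that has one.

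Let $x_i(Q)$ be the vertex of $2\mathbb Z^n$ with local coordinates in $\{2i,2i+1\}^n$. From it draw the segment perpendicular to the exit facet. End the segment at $x_i$ of the next cube or, if the exit is a shore facet, at its first point in $Y_i$.

For each $i$ these segments form disjoint trees. Each tree lies in one district and meets $Y_i$ only at one vertex, its root. We say that it is *rooted at* the corresponding shore facet. Exactly one $i$-tree meets each dry $Q$.

The segments approach $\partial Q$ only near centres of facets leading to dry cubes or to lake $i$. So they avoid $Y_{i'}$ for $i'\ne i$. Trees with different labels $i$ are also disjoint. Indeed, a point of an $i$-tree in $Q$ shares at least $n-1$ coordinates with $x_i(Q)$, the points $x_i(Q)$ differ in every coordinate, and $2(n-1)>n$.

**Step 3: balancing.** Steps 1 and 2 wet fewer than $c_0N^{n-1}$ subcubes of $Q$, for an integer $c_0=c_0(n,m)$. Put $Z=N^n-c_0N^{n-1}$. For large $N$ we have $N^{n-1}<Z<N^n$.

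The box $x_m(Q)+[0,M/2]^n$ avoids all $Y_i$ and all $i$-trees with $i<m$. Enlarge the $m$-tree in this box by repeatedly adding a grid edge to a new vertex. Each addition wets two subcubes. At least $(M/4)^n-nM>c_0N^{n-1}$ additions are available.

If $Z^k\omega(Q)\ge\omega_0$, stop when $Z$ or $Z+1$ dry subcubes remain. Otherwise stop when $Z-1$ or $Z$ remain. Divide $\omega(Q)$ equally among them. This preserves (6).

Let $X_i^{k+1}$ be $Y_i$ together with its trees.

**Verification of $(*)$.** Complexes are closed, so changing an even entry of a dry index by $\pm1$ gives a dry index. Hence every dry subcube of $Q$ is connected within $Q$ to one whose entries are all odd.

The trees wet only cubes with at most one odd entry. Moving an extreme local coordinate inward never leads from an unflooded subcube to a flooded one. We can therefore change one coordinate at a time by $2$, passing through cubes with at least $n-1\ge2$ odd entries. In this way we first leave the boundary layer of $Q$ and then reach any inner subcube with all entries odd. This proves connectedness.

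Finally, consider the cube centred on the first edge of the segment from $x_i(Q)$. Its lateral neighbours are inner subcubes with two odd entries, so they are dry. This gives an $i$-shore facet.

**The limit sets.** We have $A_i^k\subset\operatorname{int}A_i^{k+1}$. So the sets $D_i=\bigcup_kA_i^k$ are open, connected and disjoint. The remaining set $W$ is the intersection over $k$ of the unions of the dry $k$-cubes. By (6) these unions have volume $O(Z^kN^{-nk})$, so $W$ is null.

Place the mass $\omega(Q)$ at the centre of each dry $k$-cube. The resulting probability measures $\mu_k$ converge weakly to a measure $\mu$ on $W$, with $\mu_k(\zeta)=\mu(\zeta)+O(\ell_k)$ for Lipschitz $\zeta$.

### 3.2. Parametrizing a layer

Fix $i$ and omit it from the notation. Call $A^{k+1}\setminus\operatorname{int}A^k$ *layer $k$*. Again use units with $\ell_{k+1}=1$.

For $0\le t\le1$, let $g_t$ be the piecewise affine homeomorphism of $\mathbb R$ taking $2Nj\pm N/2$ to $2Nj\pm(N/2+t)$ for all $j\in\mathbb Z$. Put $G_t=g_t\times\dots\times g_t$.

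The map $G_t$ takes the open and the closed $N/2$-neighbourhood of each cell of $X^k$ onto the corresponding $(N/2+t)$-neighbourhood. Thus $(y,t)\mapsto G_t(y)$ is a homeomorphism from $\partial A^k\times[0,1]$ onto $(A^k)^{+1}\setminus\operatorname{int}A^k$. It is smooth and bi-Lipschitz over each shore facet $F$, and $G_1(F)$ is a union of unit facets.

Next, build $X^{k+1}$ from $Y$ one edge at a time, always joining a vertex $v$ of the current complex $X$ to a vertex $v'\notin X$. This adds to $X^{+1/2}$ a box $b$ made of two unit cubes. No cell of $X$ contains $v'$. Therefore $b$ meets $X^{+1/2}$ exactly in one facet $f$ of the unit cube $q$ centred at $v$.

Stretch $q$ onto the convex box $q\cup b$, linearly along each ray from $v$. This moves only points in the pyramid with apex $v$ and base $f$. Extended by the identity, it gives a map $X^{+1/2}\to X^{+1/2}\cup b$ that is bi-Lipschitz with a constant depending only on $n$. It fixes $A^k$, maps $f$ onto the union of the new boundary facets, and fixes all other boundary facets.

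Let $\Theta:(A^k)^{+1}\to A^{k+1}$ be the composition of all these stretches. A point is moved only by stretches within one district, and there are at most $N^{2n}$ of those. So $\Theta$ is bi-Lipschitz uniformly in $k$. The map
$$\Psi(y,t)=\Theta(G_t(y))$$
parametrizes layer $k$ by $\partial A^k\times[0,1]$, with $\Psi(y,0)=y$. All these maps are semialgebraic, so $\Psi$ and $\Psi(\cdot,1)$ are smooth off closed null sets.

Let $t_k$ be the coordinate $t$ on layer $k$, extended by $0$ in $A^k$ and by $1$ outside $A^{k+1}$. On $A^{k+1}$ it equals $\operatorname{dist}_\infty(\Theta^{-1}x,A^k)$. In the original units it therefore has Lipschitz constant $O(1/\ell_k)$.

For a shore $k$-facet $F$, the set $\Psi(F,1)$ is a union of shore $(k+1)$-facets, which we call its *children*. Every shore $(k+1)$-facet has exactly one parent.

### 3.3. Distributing the flux

Write $\sigma_F$ for normalized surface measure on a facet $F$.

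**Lemma 3.** *There are weights $\nu(F)\asymp Z^{-k}$ on the shore $k$-facets, with sum one in each generation, such that $\nu(F)$ is the sum of the weights of its children. The measures $\sigma^k=\sum_F\nu(F)\sigma_F$ converge weakly to $\mu$.*

*Proof.* The *home* of a shore $k$-facet is the dry $(k-1)$-cube containing its adjacent dry cube. For $k=0$ the home is $C$. A child of $F$ is of one of two types.

(a) It lies in $G_1(F)$. Then its home touches $F$.

(b) It bounds a cube of the tree rooted at $F$. Then that tree passes through its home. This is because trees cross facets of $k$-cubes only perpendicularly, so the two cubes adjacent to the child lie in the same $k$-cube.

In either case the home of the child meets the home $H$ of $F$. Summing side lengths gives
$$\text{all descendants of }F\text{ have their homes in }H^{+2\ell_k}.\tag{7}$$

We next find a dry cube served only by descendants of $F$. In the dry $k$-cube adjacent to $F$, take the subcube $Q$ whose local coordinate towards $F$ is $\pm(M-1)$ and whose other local coordinates are $-\lfloor M/2\rfloor$. It is dry, adjacent to the flooded layer along $F$, and far from all trees and from the other facets of that $k$-cube.

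Every shore $(k+1)$-facet touching $Q$ is therefore a child of $F$, and one of these is the exit facet of $Q$. By (a) and (b), every shore $(k+2)$-facet with home $Q$ descends from $F$.

Let $Q'$ be the subcube of $Q$ with all entries odd and local coordinates in $\{0,1\}^n$. It is dry, and its distance from $\partial Q$ exceeds $2\ell_{k+2}$. By (7), a shore facet with home inside $Q'$ has an ancestor of generation $k+2$ with home $Q$. So it descends from $F$.

Now fix a large $j$. For each dry $(j-1)$-cube, use $(*)$ to select one shore $j$-facet with that home, and give it the mass of that cube. For a shore $k$-facet $F$ with $k\le j-3$, let $\nu_j(F)$ be the total mass given to its descendants.

We have $\nu_j(F)\ge\omega(Q')$. By (7), $\nu_j(F)$ is at most the mass of boundedly many dry $k$-cubes. Hence $\nu_j(F)\asymp Z^{-k}$ by (6). Also by (7), for Lipschitz $\zeta$,
$$\sum_F\nu_j(F)\sigma_F(\zeta)=\mu_{j-1}(\zeta)+O(\ell_k),$$
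uniformly in $j$. A diagonal subsequence as $j\to\infty$ gives $\nu$. ∎

### 3.4. Potential and current

Define $\beta\in(1,2)$ by $Z=N^{\beta+n-2}$, and put $\theta=1-1/\beta$. Set
$$u=1-\sum_{k\ge0}(\ell_k^\beta-\ell_{k+1}^\beta)\,t_k.$$
On layer $k$ we have $u\asymp\ell_k^\beta$ and $|\nabla u|\lesssim\ell_k^{\beta-1}$. So $u$ is Lipschitz. It equals $1$ on $C_i$, lies in $(0,1)$ on $L_i$, and vanishes outside $D_i$.

Let $k\ge1$ and let $F$ be a shore $k$-facet. Let $f_0$ be the density of $\sigma^k$ on $F$, and let $f_1$ be the density of the pullback of $\sigma^{k+1}$ under $\Psi(\cdot,1)$. By Lemma 3 they have equal integrals, and
$$f_0,f_1\asymp Z^{-k}\ell_k^{1-n}=\ell_k^{\beta-1}.$$
Solve $\Delta g=f_0-f_1$ on the cube $F$ with zero Neumann data. Even reflection reduces this to a periodic Poisson equation with bounded right side. So $\nabla g$ is continuous and $|\nabla g|\lesssim\ell_k^\beta$. The field
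$$V=-\big(\nabla g,\ (1-t)f_0+tf_1\big)$$
on $F\times[0,1]$ is divergence free and has zero lateral flux. Define $J$ on layer $k$ by
$$J\circ\Psi=\frac{D\Psi\,V}{|\det D\Psi|}.$$

For $k=0$, replace $\sigma^0$ by $\sigma_i$. Use the same construction with $F$ replaced by all of $\partial C_i$, identified radially with the unit sphere, and solve the Poisson equation on the sphere.

In every layer, for Lipschitz $\zeta$,
$$\int_{\text{layer }k}J\cdot\nabla\zeta=\sigma^k(\zeta)-\sigma^{k+1}(\zeta),\qquad |J|\lesssim\ell_k^{\beta-1},\qquad J\cdot\nabla u\asymp\ell_k^{2\beta-2}.$$
The last relation holds because $u\circ\Psi$ depends only on $t$, with derivative $-(\ell_k^\beta-\ell_{k+1}^\beta)$, while $|\det D\Psi|\asymp\ell_k$. Put $J=0$ outside $L_i$. Summing over $k$ gives
$$\int J\cdot\nabla\zeta=\sigma_i(\zeta)-\mu(\zeta).\tag{8}$$

Each layer has an open subset of full measure on which $J$ and $\nabla u$ are continuous. Apply Lemma 1 there to $\ell_k^{1-\beta}(\nabla u,J)$, with $\eta=\frac12\ell_k^{1-\beta}\min(u,1-u)$. One value of $\Lambda$ works for all $i$ and $k$.

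Multiply the resulting perturbations by $\ell_k^{\beta-1}$ and add them all to $u$ and $J$. We obtain a Lipschitz function $u_i$ and a current $\gamma\nabla u_i$ with $\gamma\in\{a,b\}$. The choice of $\eta$ preserves the required values of $u$. On layer $k$ we have $u_i\asymp\ell_k^\beta$ and $|\nabla u_i|\asymp\ell_k^{\beta-1}$, which is (4).

The added currents are divergence free, so (8) gives (5) for Lipschitz $\zeta$. Mollification extends it to $\mathcal H$. Proposition 2 is proved. ∎

## 4. Proof of Theorem A and Corollary C

After a similarity, we may assume that $C$ is the cube of Section 3.

### 4.1. A self-similar medium

On each $L_i$ define
$$\kappa=\gamma\,|\nabla u_i|^2\,u_i^{-2\theta}.$$
By (4), this is bounded above and below by positive constants.

Let $r=1/(2s+1)$, and let $\phi_i$ be the homothety of ratio $r$ taking $C$ onto $C_i$. A *word* will mean a sequence $v=v_1\dots v_k$ in $\{1,\dots,m\}$ with $k=|v|\ge1$ and $v_1\in\{1,2\}$. Put $\phi_v=\phi_{v_1}\circ\dots\circ\phi_{v_k}$ and $C_v=\phi_v(C)$. Let $\sigma_v$ be normalized surface measure on $\partial C_v$. Set
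$$D=D_1\cup D_2,\qquad K=\bigcap_k\bigcup_{|v|=k}C_v.$$
The Cantor set $K$ is null, since $mr^n<1$.

The *shells* of generation $0$ are $L_1$ and $L_2$. Those of generation $k\geq1$ are the sets $\phi_v(L_i)$ with $|v|=k$ and $0\le i\le m$. The shells are disjoint and cover $D$ up to a null set.

On $\phi_v(L_i)$, define $\gamma$ and $\kappa$ by composition with $\phi_v^{-1}$. Off the shells, let $(\gamma,\kappa)$ be the medium given in Theorem A. Each shell $L$ carries copies $u_L,\sigma_L,\mu_L$ of $u_i,\sigma_i,\mu$. In generation $k$ they satisfy
$$\int_L\gamma\nabla u_L\cdot\nabla\zeta=r^{k(n-2)}\big(\sigma_L(\zeta)-\mu_L(\zeta)\big),\qquad \kappa=r^{2k}u_L^{-2\theta}\gamma|\nabla u_L|^2\ \text{ on }L.\tag{9}$$
Take $\zeta=g(u_L)$ with $g\in C^1[0,1]$. This shows that $u_L$ pushes $\gamma|\nabla u_L|^2dx$ forward to $r^{k(n-2)}dt$ on $(0,1)$. Hence it pushes $\kappa\,dx|_L$ forward to $r^{kn}t^{-2\theta}dt$.

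Call a function on $D$ a *tree function* if on every shell $L$ it is a function of $u_L$. Let $P$ be the orthogonal projection of $L^2(D,\kappa\,dx)$ onto the tree functions. It is a conditional expectation, so it commutes with multiplication by bounded tree functions.

Pair $L_1$ with $L_2$, and pair the remaining shells by exchanging the first letters $1$ and $2$. Let $R$ act on tree functions by exchanging their one-variable profiles on paired shells. By the pushforward formulas, $R$ preserves the $L^2(\kappa\,dx)$ norm and the energy $\int_D\gamma|\nabla\cdot|^2$.

### 4.2. The projection also splits the energy

**Lemma 4.** *Let $\varphi\in C_c^\infty(\mathbb R^n)$. Extend $P\varphi$ and $RP\varphi$ by the constant $\mu(\varphi)$ outside $D$. Then both have representatives in $\mathcal H$, with profiles in $H^1(0,1)$ on every shell. The function $\psi=\varphi-P\varphi$ vanishes on $K$. For every shell $L$ and every $g\in L^2(0,1)$,*
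$$\int_Lg(u_L)\,\psi\,\gamma|\nabla u_L|^2=0,\qquad\int_Lg(u_L)\,\gamma\nabla u_L\cdot\nabla\psi=0.\tag{10}$$

*Proof.* Write $P\varphi=\bar\varphi_L(u_L)$ on $L$. The weights $\kappa$ and $\gamma|\nabla u_L|^2$ differ by a function of $u_L$, so they give the same conditional expectation. This proves the first identity.

For $g\in C^1[0,1]$, put $\zeta=g(u_L)\varphi$ in (9):
$$r^{-k(n-2)}\int_Lg(u_L)\gamma\nabla u_L\cdot\nabla\varphi=g(1)\sigma_L(\varphi)-g(0)\mu_L(\varphi)-\int_0^1g'\bar\varphi_L\,dt.$$
By Cauchy–Schwarz, the left side is a bounded functional of $g\in L^2(0,1)$. It follows that $\bar\varphi_L\in H^1(0,1)$, that this functional is $\int_0^1g\bar\varphi_L'\,dt$, and that
$$\bar\varphi_L(0)=\mu_L(\varphi),\qquad\bar\varphi_L(1)=\sigma_L(\varphi).\tag{11}$$
Approximating $\bar\varphi_L$ in $H^1(0,1)$ by smooth functions shows that $\bar\varphi_L(u_L)\in\mathcal H$. Its gradient is $\bar\varphi_L'(u_L)\nabla u_L$ on $L$ and zero elsewhere. The second identity in (10) follows. In particular, the energy of $\bar\varphi_L(u_L)$ is at most $\int_L\gamma|\nabla\varphi|^2$.

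Let $e_L$ be $\bar\varphi_L(u_L)$ minus its constant value near infinity, and consider the series $\mu(\varphi)+\sum_Le_L$. By (11), it telescopes. Its partial sum over generations less than $k$ equals $P\varphi$ on the shells of those generations, equals $\mu(\varphi)$ outside $D$, and equals $\sigma_v(\varphi)$ on each $C_v$ with $|v|=k$.

On $C_v$, all later partial sums lie between the minimum and maximum of $\varphi$ on $C_v$. So the series converges uniformly, and its sum equals $\varphi$ on $K$. The gradients of its terms live on disjoint shells and have finite total energy. Thus $P\varphi\in\mathcal H$.

The same argument with exchanged profiles applies to $RP\varphi$, because $\mu_{L_1}=\mu_{L_2}=\mu$. ∎

### 4.3. Two gauge factors

The function $U=m(1-u_0)+u_1+\dots+u_m$ is nonnegative and vanishes outside $C$. By (5), for every word $v$,
$$\int\gamma\nabla(U\circ\phi_v^{-1})\cdot\nabla\zeta=r^{|v|(n-2)}\Big(\sum_{i=1}^m\sigma_{vi}(\zeta)-m\,\sigma_v(\zeta)\Big).\tag{12}$$
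Our choice of $s$ gives $\rho:=1/(mr^{n-2})<1$. For $j=1,2$ define
$$h_j=u_j+\sum_{v:\,v_1=j}\rho^{|v|}\,U\circ\phi_v^{-1}.$$
Terms with equal $|v|$ have disjoint supports, so the series converges uniformly. The gradients of the terms live on disjoint sets, and their energies sum to at most a constant times $\sum_k\rho^k$. Hence $h_j\in\mathcal H$.

The function $h_j$ is affine in $u_L$ on each shell. It is positive exactly on $D_j$ and is at least $1$ on $C_j$. Also $Rh_1=h_2$.

By (5) and (12), the partial sum $h_j^{(k)}$ over $|v|\le k$ satisfies
$$\int\gamma\nabla h_j^{(k)}\cdot\nabla\zeta=m^{-k}\sum_{|v|=k+1,\ v_1=j}\sigma_v(\zeta)-\mu(\zeta).$$
If $\zeta\in\mathcal H$ vanishes on $K$, the right side tends to $-\mu(\zeta)$ for both values of $j$.

Choose $\varepsilon>0$ with $\varepsilon\sup h_j\le\frac12$, and put
$$w_1=1+\varepsilon(h_1-h_2),\qquad w_2=1-\varepsilon(h_1-h_2).$$
These functions take values in $[\frac12,\frac32]$ and equal $1$ outside $D$. They satisfy $Rw_1=w_2$ and
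$$\int_D\gamma\nabla w_j\cdot\nabla\zeta=0\qquad(\zeta\in\mathcal H,\ \zeta|_K=0).\tag{13}$$

The two media are
$$(\gamma_j,\kappa_j)=(w_j^2\gamma,\ w_j^2\kappa),\qquad j=1,2.$$
Both coefficients differ at every point of $D$.

### 4.4. The intertwining operator

Define $S\varphi=\varphi$ outside $D$, and
$$S\varphi=RP\varphi+\frac{w_1}{w_2}(\varphi-P\varphi)\quad\text{on }D.\tag{14}$$
Each $w_j$ is a tree function. So the splitting by $P$ is orthogonal for both weights $\kappa_j$, and multiplication by $w_1/w_2$ preserves $\ker P$. Each term in (14) is isometric from the weight $\kappa_1$ to the weight $\kappa_2$ on its own summand. The same formula with $w_1$ and $w_2$ exchanged gives the inverse. Thus $S$ is unitary.

Let $\varphi\in C_c^\infty$ and $\psi=\varphi-P\varphi$. With the extensions of Lemma 4, formula (14) holds on all of $\mathbb R^n$. Hence $S\varphi\in H^1$.

On each shell, $w_1$ and $w_2$ are affine functions of $u_L$. So (10) removes the cross terms in both energies:
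$$\int_D\gamma_1|\nabla\varphi|^2=\int_Dw_1^2\gamma|\nabla P\varphi|^2+\int_Dw_1^2\gamma|\nabla\psi|^2,$$
$$\int_D\gamma_2|\nabla S\varphi|^2=\int_Dw_2^2\gamma|\nabla RP\varphi|^2+\int_Dw_2^2\gamma\Big|\nabla\frac{w_1\psi}{w_2}\Big|^2.$$
The first terms on the right agree, by pairing shells and using $Rw_1=w_2$.

For the second terms, put $\chi=w_1\psi$ and use the pointwise identity
$$w_j^2\,|\nabla(\chi/w_j)|^2=|\nabla\chi|^2-\nabla w_j\cdot\nabla(\chi^2/w_j).$$
The function $\chi^2/w_j$ belongs to $\mathcal H$ and vanishes on $K$. By (13), both second terms equal $\int_D\gamma|\nabla\chi|^2$.

Outside $D$, the gradients of $\varphi$ and $S\varphi$ agree a.e. This proves (2) for $\varphi\in C_c^\infty$, and by density for $\varphi\in H^1$. The same argument applies to $S^{-1}$, so $S$ maps $H^1$ onto itself.

### 4.5. Equality of the measurements

The operator $S-I$ depends only on values in $C$, and its output vanishes outside $C$. Using a cutoff, $S$ therefore defines bijections of $L^2(\Omega)$, $H^1(\Omega)$ and $H_0^1(\Omega)$. By polarization,
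$$\int_\Omega\kappa_2\,Su\,S\zeta=\int_\Omega\kappa_1u\zeta,\qquad\int_\Omega\gamma_2\nabla Su\cdot\nabla S\zeta=\int_\Omega\gamma_1\nabla u\cdot\nabla\zeta.$$
The same identities hold on $\mathbb R^n$.

Thus $S$, applied at each time, takes weak solutions for the first medium bijectively to weak solutions for the second. This applies both to (1) and to the equation at any frequency. The operator changes nothing outside $C$, and it fixes data supported outside $C$. Conclusions 1–3 follow, and Theorem A is proved. ∎

### 4.6. Proof of Corollary C

Use a background of the form $(w_0^2\gamma,w_0^2\kappa)$.

First take $w_0=\min(w_1,w_2)$. Since $w_1>w_2$ on $D_1$ and $w_2>w_1$ on $D_2$, medium $j$ is this background with the positive obstacle $D_j$. These obstacles are connected and disjoint.

For the second assertion, take $w_0=w_2$ on $C_1$, $w_0=w_1$ on $C_2$, $w_0=\frac14$ on the rest of $C$, and $w_0=1$ outside $C$. The obstacles are now $\operatorname{int}C\setminus C_2$ and $\operatorname{int}C\setminus C_1$. On obstacle $j$ we have $w_j-w_0\ge\min(2\varepsilon,\frac14)$. ∎

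## 5. Proof of Theorem B

**Reduction to the background solution.** Let $\hat u=\int_0^\infty e^{-\tau t}u\,dt$ and $I_\infty=\int\kappa_0f(\hat u-v)$. Energy conservation gives $\|u(t)\|_2\lesssim t$, so
$$I=I_\infty+O(\tau^{-1}e^{-\tau T}).$$
If there is no obstacle, then $I_\infty=0$ and we are done.

Put $\mathcal E(y,z)=\int(\gamma\nabla y\cdot\nabla z+\tau^2\kappa yz)$, and define $\mathcal E_0$ likewise for the background. For all $z\in H^1$ we have $\mathcal E(\hat u,z)=\int\kappa_0fz=\mathcal E_0(v,z)$. Therefore
$$I_\infty=\max_z\big(2\mathcal E_0(v,z)-\mathcal E(z,z)\big)-\mathcal E_0(v,v).$$
Taking $z=v$ gives a lower bound, and maximizing the integrand pointwise gives an upper bound:
$$\int\Big[(\gamma_0-\gamma)|\nabla v|^2+\tau^2(\kappa_0-\kappa)v^2\Big]\le I_\infty\le\int\Big[\frac{\gamma_0}\gamma(\gamma_0-\gamma)|\nabla v|^2+\tau^2\frac{\kappa_0}\kappa(\kappa_0-\kappa)v^2\Big].$$
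So $I_\infty$ has the asserted sign, and $|I_\infty|$ is comparable to
$$\Phi(\tau)=\int_{\mathcal O}\Big[|\gamma-\gamma_0||\nabla v|^2+\tau^2|\kappa-\kappa_0|v^2\Big].$$
It remains to prove that $(2\tau)^{-1}\log\Phi(\tau)\to-\delta$.

**Upper bound.** Admissible functions are uniformly Lipschitz, and their class is closed under maxima and locally uniform limits. So $d$ and $\psi=\min(d,\delta)$ are admissible.

For $\tau\ge1$ put $z=e^{(\tau-1)\psi}v$. Testing the equation for $v$ with $e^{2(\tau-1)\psi}v$ gives
$$\int\gamma_0|\nabla z|^2+(2\tau-1)\int\kappa_0z^2\le\int\kappa_0fz.$$
Hence $z$ is bounded in $H^1$. Since $\psi=\delta$ on $\mathcal O$, we obtain $\Phi(\tau)\lesssim\tau^2e^{-2\tau\delta}$.

**Lower bound.** Testing with the negative part of $v$ shows that $v\ge0$. Put
$$V=v+e^{-(\delta+1)\tau},\qquad\psi_\tau=\tau^{-1}\max(0,-\log V).$$
Then $0\le\psi_\tau\le\delta+1$. For $\zeta\in C_c^\infty$, test the equation with $\zeta^2/V$. With $A=\|\gamma_0^{1/2}\zeta\nabla\log V\|_2$, this gives
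$$A^2+\int\frac{\kappa_0f\zeta^2}V\le\tau^2\int\kappa_0\zeta^2+2A\,\|\gamma_0^{1/2}\nabla\zeta\|_2.$$
Consequently
$$\limsup_{\tau\to\infty}\int\gamma_0\zeta^2|\nabla\psi_\tau|^2\le\int\kappa_0\zeta^2,\qquad\int_B\frac fV=O(\tau^2).$$
The second estimate implies that $\psi_\tau\to0$ in measure on $B$. By the first, every sequence $\tau\to\infty$ has a subsequence along which $\psi_\tau$ converges a.e. and weakly in $H^1_{\rm loc}$. The limit is admissible, so it is at most $d$.

Fix $0<\varepsilon<1$ and a nonzero $\zeta\in C_c^\infty$ with $\zeta\ge0$, supported in $\{x\in\mathcal O:d(x)<\delta+\varepsilon\}$. Since $V\ge e^{-\tau\psi_\tau}$, along the subsequence we have $e^{(\delta+\varepsilon)\tau}v\to\infty$ a.e. on $\operatorname{supp}\zeta$. Fatou's lemma gives
$$e^{(\delta+\varepsilon)\tau}\int\kappa_0v\zeta\to\infty.$$
The original sequence was arbitrary, so this holds as $\tau\to\infty$.

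Moreover $\int\kappa_0v\zeta=-\tau^{-2}\int\gamma_0\nabla v\cdot\nabla\zeta$. So for large $\tau$, the $L^2$ norms of both $v$ and $\nabla v$ on $\operatorname{supp}\zeta$ exceed $e^{-(\delta+\varepsilon)\tau}$. One of the two contrasts is bounded below there, and hence $\Phi(\tau)\gtrsim e^{-2(\delta+\varepsilon)\tau}$. Letting $\varepsilon\to0$ completes the proof. ∎
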